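\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\N}{\mathcal N}
\newcommand{\Dom}{\mathcal O}
\newcommand{\tru}{\theta^{\dagger}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\T}{\mathsf T}

\title{Derivative-free Bayesian Inversion from a Cold Start:\\ A Sharp Stability Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
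\maketitle

\begin{abstract}
How many runs of a black-box forward model does it take to sample the posterior of a nonlinear inverse problem, given no initial guess, no derivatives and no adjoint?
We show that the answer is governed by the exponent $\eta$ in the H\"older stability estimate of the problem.
Let $m$ be the number of prior modes whose variance exceeds that of the noise.
If $\eta>1/2$, then an ensemble Kalman continuation followed by a Gibbs correction samples the posterior to accuracy $\varepsilon\ge e^{-m}$ in total variation with $O(m\log^2(m/\varepsilon))$ forward evaluations and polynomially many arithmetic operations.
No convexity is assumed, and the number of evaluations does not depend on the dimensions of the parameter and the data.
It is optimal up to the logarithms, even among linear problems.
The threshold is sharp: for every $\eta<1/2$ there are problems that require $e^{cm}$ evaluations, even when derivatives are supplied.
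We verify the hypotheses for Darcy flow with pointwise pressure measurements.
\end{abstract}

\begin{quotation}
\noindent\textbf{AMS subject classifications}: 62F15, 65C05, 65N21, 65Y20.
\end{quotation}

\section{Introduction}

\subsection{Overview}

We wish to recover a parameter $\tru\in\R^d$ from data
\begin{equation}\label{eq:data}
  y=G(\tru)+\gamma W,\qquad W\sim\N(0,I_K),
\end{equation}
where $G:\R^d\to\R^K$ is a nonlinear forward model and $\gamma>0$ is the noise level.
With a Gaussian prior $\mu_0$, the posterior is
\begin{equation}\label{eq:posterior}
  \pi(\mathrm d\theta)\propto e^{-\Phi(\theta)}\mu_0(\mathrm d\theta),\qquad
  \Phi(\theta)=\frac1{2\gamma^2}|y-G(\theta)|^2 .
\end{equation}
Typically $G$ is a PDE solver that can be run but not differentiated, $d$ and $K$ are large, and $\gamma$ is small.

Pavliotis, Stuart and Vaes~\cite{PSV} sought a method for this situation which needs few runs of $G$ and which, unlike ensemble Kalman methods, can be refined towards the true posterior.
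They precondition with an ensemble Kalman method and then run a derivative-free multiscale dynamics.
They prove that this dynamics approximates a Langevin diffusion on bounded time intervals.
The cost of producing a posterior sample is left open.
The difficulty is that $\Phi$ is not convex and its wells have depth of order $\gamma^{-2}$, so a local dynamics that starts in the wrong well can stay there for an exponentially long time.

This paper determines that cost under a stability estimate of the form
\begin{equation}\label{eq:informal}
  \|\theta-\theta'\|\le L\,|G(\theta)-G(\theta')|^{\eta}
\end{equation}
on bounded sets of a smoothness class.
Such estimates are the usual route to posterior consistency~\cite{MNP,Nickl}.
We show that they also decide the computational problem.
When $\eta>1/2$, the nonlinear problem takes as many forward evaluations as a linear one, up to logarithms and a start-up cost independent of $\gamma$.
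When $\eta<1/2$, it can take exponentially many.

\subsection{Literature Review}

Ensemble Kalman methods for inversion~\cite{ILS} and sampling~\cite{EKS,ALDI} use only forward evaluations, but they do not reproduce the posterior for nonlinear $G$~\cite{ESS}.
Recent work treats the ergodicity of their gradient-based versions~\cite{TC} and the parallelization of derivative-free Markov chains~\cite{PZ}.
The pCN algorithm is exact and has a spectral gap independent of $d$~\cite{HSV}, but that gap degenerates as $\gamma\to0$.
For log-concave targets, function values suffice to sample from a cold start at a cost polynomial in $d$; see~\cite{KV,LPST} for recent bounds.
Surrogate models~\cite{CD,CES} reduce the number of runs of $G$, but a non-convex sampling problem remains to be solved for the surrogate.

The closest results are the polynomial-time guarantees of Nickl and Wang~\cite{NW} and Bohr and Nickl~\cite{BN}, presented in the monograph~\cite{Nickl}.
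These authors show that the posterior is log-concave on a small region that carries most of its mass, and they run a Langevin algorithm on a convexified surrogate.
Their general theorems need gradients, a stability estimate for the linearization of $G$ in addition to~\eqref{eq:informal}, and a starting point inside the region.
Such starting points have been constructed for particular elliptic equations by exploiting the form of the PDE~\cite{NW,Wang}.
We know of no construction for a general forward model.
Bandeira, Maillard, Nickl and Wang~\cite{BMNW} show that local Markov chains can take exponential time from a cold start, even when the posterior is unimodal.

Several of our ingredients come from deterministic regularization theory.
The iteratively regularized Gauss--Newton method is due to Bakushinskii~\cite{Bak}, and it is analyzed with random noise in~\cite{BHM}.
De Hoop, Qiu and Scherzer identified the exponent $1/2$ as a condition for local convergence of Landweber iteration~\cite{dHQS1}, and they proposed continuation through nested subspaces~\cite{dHQS2}.
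Alberti and Santacesaria~\cite{AS} initialize finite-dimensional problems by a lattice search.
Our last stage uses local convexification as in~\cite{NW}, the proximal sampler of~\cite{LST,CCSW}, and a rejection step of the type used in~\cite{FYC}.

\subsection{Our Contributions}

\begin{itemize}
  \item For $\eta>1/2$ we give a method that samples the posterior from a cold start, in polynomial time, with a number of forward evaluations that is nearly linear in the effective dimension (Theorem~\ref{thm:main}).
  To our knowledge this is the first polynomial-time guarantee for a general class of stable nonlinear inverse problems that needs no warm start.
  It also needs no derivatives and no hypothesis of linearized stability, which we deduce from~\eqref{eq:informal}.
  \item We prove that the number of evaluations is optimal up to logarithms, and that the condition $\eta>1/2$ cannot be relaxed to any $\eta<1/2$ (Theorem~\ref{thm:lower}).
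  \item For Darcy flow with $K$ pressure measurements and a sufficiently smooth prior, we obtain a posterior sample from $O(K^{1/7}\log^2K)$ PDE solves (Proposition~\ref{prop:darcy}).
\end{itemize}
Section~\ref{sec:method} describes the method and states the results.
Section~\ref{sec:darcy} treats Darcy flow, and Section~\ref{sec:conclusions} lists limitations and open problems.
The proofs are in the appendices.

\section{Presentation of the Method and Main Results}\label{sec:method}

\subsection{Setting}

We work in the eigenbasis $e_1,\dots,e_d$ of the prior covariance, and set
\[
  \|\theta\|_a^2=\sum_{j=1}^d j^{2a}\theta_j^2,\qquad
  \mu_0=\N(0,\Sigma),\qquad \Sigma=\operatorname{diag}(j^{-2s-1}).
\]
For real $n\ge1$, let $E_n$ be the span of the $e_j$ with $j\le n$, let $P_n$ be the orthogonal projection onto $E_n$, and put $t_n=n^{2s+1}$.
The \emph{effective dimension} is
\[
  m=\gamma^{-2/(2s+1)},\qquad\text{so that}\qquad t_m=\gamma^{-2}.
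\]
Fix $R>0$ and exponents satisfying
\begin{equation}\label{eq:exponents}
  r\ge1,\qquad s\ge r+\tfrac12,\qquad q\ge0,\qquad 0<\eta\le 1-q/r .
\end{equation}
Let $B=\{\|\theta\|_r\le R\}$, and let $\pi_B$ be the posterior conditioned on $B$.

\begin{assumption}\label{ass}
The map $G$ is $C^2$ on a neighborhood of $B$, and for all $\theta,\theta'\in B$ and $k,k'\in\R^d$,
\begin{align}
  |DG(\theta)k|&\le L\|k\|_0,\tag{H1}\label{H1}\\
  |D^2G(\theta)[k,k']|&\le L\|k\|_q\|k'\|_q,\tag{H2}\label{H2}\\
  \bigl|(D^2G(\theta)-D^2G(\theta'))[k,k']\bigr|&\le L\|\theta-\theta'\|_{r-1}\|k\|_q\|k'\|_q,\tag{H3}\label{H3}\\
  \|\theta-\theta'\|_q&\le L\bigl(|G(\theta)-G(\theta')|+\gamma\bigr)^{\eta}.\tag{H4}\label{H4}
\end{align}
The true parameter belongs to the set
\[
  \Theta=\Bigl\{\theta:\ \|\theta\|_r\le R/2\ \text{ and }\ \sum_{j\le n}j^{2s+1}\theta_j^2\le R^2n\ \text{ for all } n\ge1\Bigr\}.
\]
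\end{assumption}

\begin{remark}
The first three conditions say that $G$ is smooth.
Condition~\eqref{H4} is the stability estimate, stated in the norm that controls the curvature of $G$.
The extra term $\gamma$ accommodates finitely many measurements.
By interpolation, a map that is bi-Lipschitz in $\|\cdot\|_0$ satisfies~\eqref{H4} with $\eta=1-q/r$, which explains the last restriction in~\eqref{eq:exponents}.
For large $R$, the set $\Theta$ has prior probability close to one, uniformly in $d$.
\end{remark}

\subsection{The Method}

The method has parameters $n_0,M,\rho\ge1$ and a target accuracy $\varepsilon$.
Given a point $\bar\theta$ and a number $N\ge1$, the \emph{ensemble linearization of size $N$ at $\bar\theta$} is
\begin{equation}\label{eq:lin}
  \widehat G(\theta)=G(\bar\theta)+\widehat J(\theta-\bar\theta),\qquad
  \widehat Je_j=\begin{cases}\sigma^{-1}\bigl(G(\bar\theta+\sigma e_j)-G(\bar\theta)\bigr),& j\le N,\\ 0,& j>N,\end{cases}
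  \qquad \sigma=N^{-2s-1}.
\end{equation}
It costs at most $N+1$ evaluations of $G$.

\paragraph{Stage 1: coarse search.}
Let $\bar\theta$ minimize $t_{n_0}|y-G(\theta)|^2+\|\theta\|_{s+1/2}^2$ over the finite set $B\cap E_{n_0}\cap t_{n_0}^{-1/2}\mathbf Z^d$.

\paragraph{Stage 2: Kalman continuation.}
For $n=2n_0,4n_0,\dots$ while $n<m$, and finally for $n=m$, form the linearization of size $n$ at $\bar\theta$ and replace $\bar\theta$ by
\begin{equation}\label{eq:kalman}
  \theta^+=\operatorname*{arg\,min}_{\theta\in E_n}\ t_n|y-\widehat G(\theta)|^2+\|\theta\|_{s+1/2}^2 .
\end{equation}
This is the Kalman update of the prior mean for the model $\widehat G$, with the noise variance inflated from $\gamma^2$ to $1/t_n$.

\paragraph{Stage 3: Gibbs correction.}
Form the linearization of size $N=Mm$ at $\bar\theta$.
Let $\widehat\Phi=|y-\widehat G|^2/(2\gamma^2)$, and let $\N(\widehat\theta,\widehat\Sigma)\propto e^{-\widehat\Phi}\mu_0$ be the posterior of the linearized model.
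Define
\begin{equation}\label{eq:weights}
  w_{n,j}=\min\bigl(j^{2s+1},\,n^{2s+1-2r}j^{2r}\bigr),\qquad
  \|k\|_{(n)}^2=\sum_jw_{n,j}k_j^2,\qquad
  |k|_*^2=t_m|\widehat Jk|^2+\|k\|_{(m)}^2 .
\end{equation}
Fix a smooth $\chi:\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[4,\infty)$.
With $S S^\T=\widehat\Sigma$, set
\[
  \widetilde\Psi(\theta)=\chi\Bigl(\frac{|\theta-\bar\theta|_*^2}{\rho^2m}\Bigr)\bigl(\Phi(\theta)-\widehat\Phi(\theta)\bigr),\qquad
  \psi(u)=\widetilde\Psi(\widehat\theta+Su).
\]
Let $\ell=4\log(\rho m/\varepsilon)$, $\Delta=1/(4\rho^2m\ell)$ and $T=\lceil2\ell/\Delta\rceil$.
Draw $u\sim\N(0,I_d)$ and repeat the following $T$ times.
\begin{enumerate}
  \item Draw $v\sim\N(u,\Delta I_d)$.
  \item Draw $u_1,u_2$ independently from $\N\bigl(\frac{v}{1+\Delta},\frac{\Delta}{1+\Delta}I_d\bigr)$.
  With probability $\min\{1,e^{\psi(u_2)-\psi(u_1)-1}\}$ set $u=u_1$; otherwise try this step again.
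\end{enumerate}
Stop early if the total number of trials reaches $16T$.
The output is $\widehat\theta+Su$.

\begin{remark}[Why the exponent $1/2$ appears]
Suppose that the current point fits the noiseless data with error $\delta$.
By~\eqref{H4} it lies within $\delta^\eta$ of the truth, so by~\eqref{H2} its linearization is wrong by $\delta^{2\eta}$ at the truth.
If $2\eta>1$ and $\delta$ is below a fixed threshold, this is much smaller than $\delta$, and each resolution provides a warm start for the next.
Reaching the threshold is a problem whose size does not depend on $\gamma$.
\end{remark}

\subsection{Main Results}

\begin{theorem}\label{thm:main}
Let~\eqref{eq:exponents} hold with $\eta>1/2$.
There are constants $n_0,M,\rho,\gamma_0,C$, depending only on $(q,r,s,\eta,L,R)$, with the following property.
Let $d,K\ge1$, $\gamma\le\gamma_0$ and $e^{-m}\le\varepsilon\le1/2$, and let Assumption~\ref{ass} hold.
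Then the method evaluates $G$ at most
\[
  C\,m\log^2(m/\varepsilon)
\]
times, and it uses at most $C(d+Km+m^2)\,m\log^2(m/\varepsilon)$ further arithmetic operations and scalar random draws.
With probability at least $1-e^{-m}$ over the noise $W$,
\[
  \bigl\|\operatorname{Law}(\text{output}\mid y)-\pi_B\bigr\|_{\TV}\le\varepsilon .
\]
\end{theorem}

The conditioning on $B$ can be dropped when the truth is drawn from the prior.

\begin{corollary}\label{cor:bayes}
Let~\eqref{eq:exponents} hold with $\eta>1/2$, let~\eqref{H1}--\eqref{H4} hold for every $R$ with some $L=L(R)$, and let $\tru\sim\mu_0$.
For each $\varepsilon\in(0,1)$ there are $C$ and $\gamma_0$, independent of $d$ and $K$, such that for $\gamma\le\gamma_0$ the method achieves
$\E\|\operatorname{Law}(\text{output}\mid y)-\pi\|_{\TV}\le\varepsilon$
with at most $Cm\log^2m$ evaluations.
\end{corollary}

We turn to lower bounds.
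An \emph{algorithm} is any randomized procedure that knows $y$, $\gamma$ and the constants above, and that learns about $G$ only by evaluating it at adaptively chosen points.
It \emph{solves} an instance $(G,\tru)$ if $\E\|\operatorname{Law}(\text{output}\mid y)-\pi_B\|_{\TV}\le1/4$.

\begin{theorem}\label{thm:lower}
Fix $R>0$.
In each of the following cases there are $L,c,\gamma_0>0$ such that the conclusion holds for all $\gamma\le\gamma_0$ and $d\ge m$.
\begin{enumerate}
  \item[(i)] Let~\eqref{eq:exponents} hold with $\eta>1/2$, and let $K=d$.
  An algorithm that solves all instances of Assumption~\ref{ass} with linear $G$ makes at least $cm$ evaluations in the worst case.
  \item[(ii)] Let $0<\eta<1/2$, $r=2/(1-2\eta)$, $q=(1-\eta)r$, $s=r+1/2$ and $K=d+1$.
  An algorithm that solves all instances of Assumption~\ref{ass} makes at least $e^{cm}$ evaluations in the worst case.
  This remains true if each evaluation also returns the derivatives of $G$ of all orders that exist at the query point.
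\end{enumerate}
\end{theorem}

\begin{remark}[The start-up cost]\label{rem:startup}
Stage~1 makes up to $(2R\sqrt{t_{n_0}}+1)^{n_0}$ evaluations.
This does not depend on $\gamma,d,K$ or $\varepsilon$, but it can be very large, and some such cost is unavoidable.
For $\eta>1/2$, the maps used to prove Theorem~\ref{thm:lower}(ii), with their block size $n$ held fixed as $\gamma\to0$, satisfy Assumption~\ref{ass} with $L=O(n^{2s})$.
The same proof shows that they require $\frac12e^{3n/8}-1$ evaluations.
\end{remark}

\section{Application to Darcy Flow}\label{sec:darcy}

Let $\Dom\subset\R^2$ be a smooth bounded domain and let $f\in C^\infty(\overline\Dom)$ be strictly positive.
The pressure $p$ associated with a log-permeability $u$ solves
\begin{equation}\label{eq:darcy}
  -\nabla\cdot(e^u\nabla p)=f\ \text{ in }\Dom,\qquad p=0\ \text{ on }\partial\Dom .
\end{equation}
We observe $p(x_i)+W_i$ for $i=1,\dots,K$, where the $W_i$ are independent $\N(0,1)$ variables and every point of $\Dom$ is within $C_0K^{-1/2}$ of some $x_i$.
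The prior on $u$ is the Gaussian measure with covariance $(I-\triangle)^{-\alpha}$, with Neumann conditions, truncated after an arbitrary number $d$ of modes.

Let $(\omega_j,\varphi_j)$ be the eigenpairs of $I-\triangle$.
The problem takes the form~\eqref{eq:data} with
\[
  s=\frac{\alpha-3}2,\qquad u=\sum_{j\le d}\theta_j\,j^{s+1/2}\omega_j^{-\alpha/2}\varphi_j,\qquad
  G(\theta)=K^{-1/2}\bigl(p(x_i)\bigr)_{i\le K},\qquad\gamma=K^{-1/2}.
\]

\begin{proposition}\label{prop:darcy}
Let $\alpha\ge9$.
For every $R$, conditions~\eqref{eq:exponents} and~\eqref{H1}--\eqref{H4} hold with $q=0$, $r=5/2$, $\eta=15/28$ and a constant $L$ independent of $d$ and $K$.
Hence Theorem~\ref{thm:main} and Corollary~\ref{cor:bayes} apply with $m=K^{1/(\alpha-2)}$.
\end{proposition}

For fixed accuracy, a posterior sample therefore costs $O(K^{1/(\alpha-2)}\log^2K)$ solves of~\eqref{eq:darcy}.
The method uses nothing about the equation except its solver and the constants in Assumption~\ref{ass}.

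\section{Conclusions and Perspectives for Future Work}\label{sec:conclusions}

H\"older stability with an exponent above $1/2$ makes nonlinear Bayesian inversion tractable from a cold start, at a nearly optimal cost in forward evaluations.
Stability with a smaller exponent does not.
The method follows the plan of~\cite{PSV}, a Kalman stage followed by a refinable derivative-free stage, although the second stage here is a Gibbs sampler rather than their multiscale dynamics.

The results concern small noise, the constants have not been optimized, and we report no numerical experiments.
Proposition~\ref{prop:darcy} requires a smooth domain and a smooth prior, so it does not cover the experiment in~\cite{PSV}, which takes $\alpha=2$ on a square.
The endpoint $\eta=1/2$ is open, as are problems with only logarithmic stability, such as the Calder\'on problem.
The hard instances of Theorem~\ref{thm:lower}(ii) are smooth but not analytic, and it would be interesting to know what can be done in polynomial time for analytic models below the threshold.

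\appendix

\section{Proof of the Main Results}\label{sec:proofs}

We use the following published results.
\begin{enumerate}
  \item[(F1)] \cite{BGL} If a density $e^{-V}$ satisfies $\nabla^2V\succeq aI$ with $a>0$, then its covariance is at most $a^{-1}I$, and it satisfies a logarithmic Sobolev inequality with constant $a$.
  Every $1$-Lipschitz $g$ then satisfies $\E e^{\lambda(g-\E g)}\le e^{\lambda^2/(2a)}$ and $\Prob(g\ge\E g+x)\le e^{-ax^2/2}$ for $x\ge0$.
  \item[(F2)] \cite[Theorem 3]{CCSW} For such a density $\nu$, consider the chain that draws $v\sim\N(u,\Delta I)$ and then draws the new $u$ from the density proportional to $\nu(u)e^{-|u-v|^2/(2\Delta)}$.
  Its law $\nu_T$ after $T$ steps satisfies $\KL(\nu_T\|\nu)\le(1+a\Delta)^{-2T}\KL(\nu_0\|\nu)$.
  \item[(F3)] (Sudakov--Fernique, \cite{Ver}) If two centered Gaussian processes satisfy $\E(X_i-X_j)^2\le\E(Y_i-Y_j)^2$ for all $i,j$, then $\E\sup X\le\E\sup Y$.
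\end{enumerate}

Until Section~\ref{sub:lower} we assume $\eta>1/2$ and $\gamma\le1$.
The letter $C$ denotes a constant that depends only on $(q,r,s,\eta,L,R)$; in particular it does not depend on $n_0$, $M$ or $\rho$.
We write $J=DG(\tru)$, and $h=\theta-\tru$ whenever a point $\theta$ is under discussion.
For $1\le n\le m$, define
\[
  |k|_n^2=t_n|Jk|^2+\|k\|_{(n)}^2,\qquad \lambda_n=n^{-s\eta-1/2},\qquad\tau_n=n^{-s(2\eta-1)} .
\]
Then $\sqrt{t_n}\,\lambda_n^2=\tau_n/\sqrt n$, and $\tau_n\to0$ because $\eta>1/2$.

The weights~\eqref{eq:weights} equal $j^{2s+1}$ for $j\le n$.
For $j>n$ they equal $t_n(j/n)^{2r}$, which is at most $(n/j)^2j^{2s+1}$.
Summing directly for the first bound, and over the blocks $2^in<j\le2^{i+1}n$ for the second, gives
\begin{equation}\label{eq:w1}
  \sum_jw_{n,j}\,j^{-2s-1}\le3n,\qquad\|\tru\|_{(n)}^2\le5R^2n .
\end{equation}
For $N\ge n$, the same formula and~\eqref{H1} give
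\begin{equation}\label{eq:w2}
  \sqrt{t_n}\,\|k-P_Nk\|_0\le(n/N)^r\|k\|_{(n)},\qquad|k-P_Nk|_n\le C\|k\|_{(n)},\qquad|P_Nk|_n\le C|k|_n .
\end{equation}
Finally,
\begin{equation}\label{eq:w3}
  |k|_{n'}^2\le(t_{n'}/t_n)\,|k|_n^2\qquad\text{for }n'\ge n .
\end{equation}

\subsection{From Stability to Coercivity}

The first lemma passes from nonlinear to linearized stability.
For the opposite direction, see~\cite{SU}.

\begin{lemma}\label{lem:stab}
For $1\le n\le m$ and all $k\in\R^d$,
\begin{equation}\label{eq:stab}
  \|k\|_r\le Cn^{-\frac12-\frac1{4r+2}}\,|k|_n,\qquad\|k\|_q\le C\lambda_n|k|_n .
\end{equation}
Moreover $|Jh|\le C(|G(\theta)-G(\tru)|+\gamma)$ for all $\theta\in B$.
\end{lemma}

\begin{proof}
Choose $b\in(0,R/2]$ with $L(L/2)^\eta b^{2\eta-1}\le1/2$, and put $k'=bk/\|k\|_r$.
Then $\tru+k'\in B$ and $\|k'\|_q\le b$.
By~\eqref{H4}, Taylor's formula and~\eqref{H2},
\[
  \|k'\|_q\le L(|Jk'|+\gamma)^\eta+L(L/2)^\eta\|k'\|_q^{2\eta}\le L(|Jk'|+\gamma)^\eta+\tfrac12\|k'\|_q .
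\]
Therefore $\|k\|_q\le C(|Jk|+\gamma\|k\|_r)^\eta\|k\|_r^{1-\eta}$.

Now normalize $|k|_n=1$ and write $x=\|k\|_r$.
We have $x\le1$ because $w_{n,j}\ge j^{2r}$.
Both $|Jk|$ and $\gamma$ are at most $t_n^{-1/2}$, so
\begin{equation}\label{eq:stab2}
  \|k\|_q\le Ct_n^{-\eta/2}x^{1-\eta}.
\end{equation}
Let $l=n^{(r+1)/(2r+1)}\le n$.
For $j>l$ we have $j^{2r}/w_{n,j}\le l^{2r-2s-1}\le l^{-2}$.
Splitting $k$ at the index $l$ gives $x\le l^{r-q}\|k\|_q+l^{-1}$.
So either $x\le2/l$, or $x\le2l^{r-q}\|k\|_q$.
In the second case,~\eqref{eq:stab2} yields
\[
  x\le Cl^{(r-q)/\eta}t_n^{-1/2}\le Cl^{2r}n^{-r-1}=C/l .
\]
This proves the first bound in~\eqref{eq:stab}.
Inserting $x\le Cn^{-1/2}$ in~\eqref{eq:stab2} proves the second.

For the last claim, put $z=G(\theta)-G(\tru)$.
Then $|Jh|\le|z|+\frac L2\|h\|_q^2\le|z|+C(|z|+\gamma)^{2\eta}$.
We conclude because $2\eta\ge1$ and $|z|+\gamma\le2LR+1$.
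\end{proof}

To control size and correlation with the noise together, we use the following norm on $\R^K$:
\[
  [z]_n=\sqrt{t_n}\,|z|+\gamma t_nn^{-1/2}\,|W\cdot z| .
\]

\begin{lemma}\label{lem:noise}
With probability at least $1-e^{-m}$, for all $1\le n\le m$, $\theta\in B$ and $k,k'\in\R^d$,
\begin{equation}\label{eq:noise}
  [Jk]_n\le C|k|_n,\qquad\bigl[D^2G(\theta)[k,k']\bigr]_n\le C\tau_nn^{-1/2}|k|_n|k'|_n .
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{sec:aux}.
Until Section~\ref{sub:lower} we fix a realization of $W$ for which~\eqref{eq:noise} holds.
Integrating along the segment from $\tru$ to $\theta\in B$, we obtain
\begin{equation}\label{eq:taylor}
  [(DG(\theta)-J)k]_n\le C\tau_nn^{-1/2}|h|_n|k|_n,\qquad
  [G(\theta)-G(\tru)-Jh]_n\le C\tau_nn^{-1/2}|h|_n^2 .
\end{equation}
Define the tempered misfit
\[
  F_n(\theta)=\frac{t_n}2\bigl(|y-G(\theta)|^2-|y-G(\tru)|^2\bigr)=\frac{t_n}2|z|^2-\gamma t_nW\cdot z,\qquad z=G(\theta)-G(\tru).
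\]

\begin{lemma}\label{lem:coercive}
There are constants $\kappa\in(0,1/16]$ and $n_*$ such that, for $n_*\le n\le m$ and all $\theta\in B$,
\[
  \kappa|h|_n^2-2\kappa\|h\|_{(n)}^2-Cn\le F_n(\theta)\le C\bigl(n+t_n\|h\|_0^2+\|h\|_{(n)}^2\bigr).
\]
\end{lemma}

\begin{proof}
By the last claim of Lemma~\ref{lem:stab} and $t_n\gamma^2\le1$, there is $\kappa\in(0,1/16]$ such that
\[
  \tfrac12t_n|z|^2\ge2\kappa t_n|Jh|^2-\tfrac12=2\kappa|h|_n^2-2\kappa\|h\|_{(n)}^2-\tfrac12 .
\]
By~\eqref{eq:noise} and~\eqref{eq:taylor},
\[
  \gamma t_n|W\cdot z|\le\sqrt n\,[z]_n\le C\sqrt n\,|h|_n+C\tau_n|h|_n^2 .
\]
This is at most $\kappa|h|_n^2+Cn$ once $n$ is large, which proves the lower bound.
The upper bound follows from the same estimate, since $|z|$ and $|Jh|$ are at most $L\|h\|_0$.
\end{proof}

\begin{lemma}\label{lem:conc}
There is a constant $\rho_1$ such that $\pi_B(|h|_m>\rho_1\sqrt m)\le e^{-2m}$ for all large $m$.
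\end{lemma}

\begin{proof}
We have $\pi_B\propto e^{-F_m}\mathbf 1_B\,\mu_0$.
By the upper bound in Lemma~\ref{lem:coercive} and the small ball estimate of Lemma~\ref{lem:ball}, the normalizing constant is at least $e^{-Cm}$.
By the lower bound in Lemma~\ref{lem:coercive} and~\eqref{eq:w1},
\[
  \int_{B\cap\{|h|_m>\rho_1\sqrt m\}}e^{-F_m}\dd\mu_0\le e^{-\kappa\rho_1^2m+Cm}\int e^{4\kappa\|\theta\|_{(m)}^2}\dd\mu_0 .
\]
The last integral equals $\prod_j(1-8\kappa v_j)^{-1/2}$, where $v_j=w_{m,j}j^{-2s-1}\le1$.
It is at most $e^{8\kappa\sum_jv_j}\le e^{3m/2}$.
It remains to take $\rho_1$ large.
\end{proof}

\subsection{Analysis of the Search and the Continuation}

\begin{lemma}\label{lem:lin}
Let $A\ge1$, and let $n\le m$ be large enough in terms of $A$ and the constants.
Suppose $|\bar\theta-\tru|_n\le A\sqrt n$, and let $N\ge n$.
Then the ensemble in~\eqref{eq:lin} lies in $B$, and
\[
  [(\widehat J-J)k]_n\le CA\tau_n|k|_n\qquad\text{for all }k\in E_N .
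\]
\end{lemma}

\begin{proof}
By~\eqref{eq:stab}, $\|\bar\theta-\tru\|_r\le CAn^{-1/(4r+2)}$.
Also $\|\sigma e_j\|_r\le N^{r-2s-1}$ for $j\le N$.
For large $n$ both are at most $R/4$, so the ensemble lies in $B$.
By~\eqref{eq:taylor}, $[(DG(\bar\theta)-J)k]_n\le CA\tau_n|k|_n$.
For $j\le N$ we have $|e_j|_n^2\le(L^2+1)N^{2s+1}$, so Taylor's formula and~\eqref{eq:noise} give
\[
  [(\widehat J-DG(\bar\theta))e_j]_n\le C\sigma\tau_n|e_j|_n^2\le C\tau_n .
\]
We sum over $j$, using $\sum_j|k_j|\le C\|k\|_r\le C|k|_n$.
\end{proof}

\begin{proposition}\label{prop:locate}
There are constants $n_0$ and $\rho_0$ such that, if $m\ge n_0$, then Stage~2 ends with a point $\bar\theta\in E_m$ satisfying $|\bar\theta-\tru|_m\le\rho_0\sqrt m$.
\end{proposition}

\begin{proof}
For $\theta\in E_n$ we have $\|\theta\|_{s+1/2}=\|\theta\|_{(n)}$, and by~\eqref{eq:w1}
\begin{equation}\label{eq:pen}
  \tfrac12\|\theta\|_{(n)}^2\ge\tfrac14\|h\|_{(n)}^2-Cn .
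\end{equation}

\emph{The search.}
Let $n=n_0\ge n_*$.
Stage~1 minimizes $F_n+\frac12\|\cdot\|_{(n)}^2$ over the grid.
Round the coordinates of $P_n\tru$ towards zero to obtain a grid point $\theta^*$.
By~\eqref{eq:w1} and~\eqref{eq:w2}, the quantities $t_n\|\theta^*-\tru\|_0^2$, $\|\theta^*-\tru\|_{(n)}^2$ and $\|\theta^*\|_{(n)}^2$ are all at most $Cn$.
So the minimum is at most $Cn$, by Lemma~\ref{lem:coercive}.
By the same lemma and~\eqref{eq:pen}, the objective is at least $\kappa|h|_n^2-Cn$ on the grid.
Hence the minimizer satisfies $|h|_{n}\le C_1\sqrt{n}$, with $C_1$ independent of $n_0$.

\emph{One Kalman step.}
Let $\bar\theta\in E_n$ and $|\bar\theta-\tru|_n\le A\sqrt n$.
For $\theta\in E_n$, write $\widehat G(\theta)-G(\tru)=Jh+\xi$, where
\[
  \xi=\bigl(G(\bar\theta)-G(\tru)-J(\bar\theta-\tru)\bigr)+(\widehat J-J)(\theta-\bar\theta).
\]
By~\eqref{eq:taylor} and Lemma~\ref{lem:lin}, if $n$ is large in terms of $A$, then
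\[
  [\xi]_n\le CA^2\tau_n(|h|_n+\sqrt n)\le\tfrac14(|h|_n+\sqrt n).
\]
The point $\theta^+$ in~\eqref{eq:kalman} minimizes over $E_n$ the function
\[
  \widehat F(\theta)=\frac{t_n}2|Jh+\xi|^2-\gamma t_nW\cdot(Jh+\xi)+\frac12\|\theta\|_{(n)}^2 .
\]
At $\theta=P_n\tru$ we have $|h|_n\le C\sqrt n$ by~\eqref{eq:w1} and~\eqref{eq:w2}, so $\widehat F\le Cn$.
For every $\theta\in E_n$, the inequality $|Jh+\xi|^2\ge\frac12|Jh|^2-|\xi|^2$ and~\eqref{eq:pen} give
\[
  \widehat F(\theta)\ge\tfrac14|h|_n^2-\tfrac12[\xi]_n^2-\sqrt n\,\bigl([Jh]_n+[\xi]_n\bigr)-Cn\ge\tfrac3{16}|h|_n^2-C\sqrt n\,|h|_n-Cn .
\]
Therefore $|\theta^+-\tru|_n\le C_2\sqrt n$, with $C_2$ independent of $A$.

\emph{Induction.}
Set $\rho_0=2^{s+1/2}\max(C_1,C_2,1)$.
Choose $n_0\ge n_*$ so that the preceding step applies with $A=\rho_0$ to all $n\ge n_0$.
Consecutive scales differ by a factor of at most $2$.
By~\eqref{eq:w3}, the output at one scale thus satisfies the hypothesis at the next.
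\end{proof}

\subsection{Analysis of the Gibbs Correction}

From now on $\rho_0$ and $\rho_1$ are absorbed in $C$ where convenient, and $t=t_m=\gamma^{-2}$.
Let $\widetilde\pi\propto e^{-\widetilde\Psi}\N(\widehat\theta,\widehat\Sigma)$.

\begin{proposition}\label{prop:surrogate}
There are constants $M$ and $\rho$ such that, for all large $m$,
\begin{equation}\label{eq:psi}
  \|\nabla^2\psi\|\le\tfrac18,\qquad|\nabla\psi|\le\tfrac18\rho\sqrt m,\qquad|\psi|\le\tfrac18\rho^2m\qquad\text{on }\R^d,
\end{equation}
and $\|\widetilde\pi-\pi_B\|_{\TV}\le2e^{-2m}$.
\end{proposition}

\begin{proof}
We choose $M$ first, then $\rho\ge\rho_0$, and then take $m$ large.
In particular $\rho\tau_m\le1$.

\emph{Step 1: norms.}
Split $k=P_Nk+(k-P_Nk)$.
Lemma~\ref{lem:lin},~\eqref{eq:w2} and~\eqref{eq:noise} give
\begin{equation}\label{eq:hatJ}
  \sqrt t\,|(\widehat J-J)k|\le C(\tau_m+M^{-r})|k|_m,\qquad[\widehat Jk]_m\le C|k|_m .
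\end{equation}
Hence $\frac12|k|_m\le|k|_*\le2|k|_m$ when $M$ and $m$ are large.
Since $\widehat\Sigma^{-1}=t\widehat J^\T\widehat J+\Sigma^{-1}$, we also have $|k|_*\le|S^{-1}k|$.
On the set $\Omega=\{|\theta-\bar\theta|_*\le2\rho\sqrt m\}$ we have $|h|_m\le5\rho\sqrt m$.
By~\eqref{eq:stab}, $\Omega\subset B$ for large $m$.

\emph{Step 2: derivatives.}
By~\eqref{eq:taylor}, $\sqrt t\,|G(\theta)-G(\tru)|$ is at most $C\rho\sqrt m$ on $\Omega$, and at most $C\sqrt m$ at $\bar\theta$.
So for all $z\in\R^K$ and $\theta\in\Omega$,
\begin{equation}\label{eq:res}
  t\,|(G(\theta)-y)\cdot z|\le C\rho\sqrt m\,[z]_m,\qquad t\,|(G(\bar\theta)-y)\cdot z|\le C\sqrt m\,[z]_m .
\end{equation}
The function $\Psi=\Phi-\widehat\Phi$ satisfies $\Psi(\bar\theta)=0$ and
\begin{align*}
  D\Psi(\bar\theta)k&=t\,(G(\bar\theta)-y)\cdot(DG(\bar\theta)-\widehat J)k,\\
  D^2\Psi(\theta)[k,k]&=t|DG(\theta)k|^2-t|\widehat Jk|^2+t\,(G(\theta)-y)\cdot D^2G(\theta)[k,k].
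\end{align*}
By~\eqref{eq:noise},~\eqref{eq:taylor},~\eqref{eq:hatJ} and~\eqref{eq:res},
\[
  |D\Psi(\bar\theta)k|\le C\sqrt m\,|k|_*,\qquad|D^2\Psi(\theta)[k,k]|\le C(\rho\tau_m+M^{-r})|k|_*^2\quad\text{on }\Omega .
\]
Put $\delta=\rho^{-1}+\rho\tau_m+M^{-r}$.
Measured in the norm $|\cdot|_*$, the derivative of $\Psi$ of order $i=0,1,2$ is then at most $C\delta(\rho\sqrt m)^{2-i}$ on $\Omega$.
The cutoff is supported in $\Omega$, and its derivative of order $i$ is at most $C(\rho\sqrt m)^{-i}$.
By the product rule, $\widetilde\Psi$ obeys the same bounds as $\Psi$, now on all of $\R^d$.
We make $C\delta\le1/8$ by our successive choices of $M$, $\rho$ and $m$.
Then~\eqref{eq:psi} follows from $|k|_*\le|S^{-1}k|$.

\emph{Step 3: concentration of $\widetilde\pi$.}
The derivative of $\widehat\Phi+\frac12\|\cdot\|_{s+1/2}^2$ at $\bar\theta$ in the direction $k$ is
\[
  t\,(G(\bar\theta)-y)\cdot\widehat Jk+\sum_{j\le m}j^{2s+1}\bar\theta_jk_j .
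\]
By~\eqref{eq:res},~\eqref{eq:hatJ} and $\|\bar\theta\|_{(m)}\le C\sqrt m$, its size is at most $C\sqrt m\,|k|_*$.
This quadratic function has Hessian $\widehat\Sigma^{-1}$ and minimizer $\widehat\theta$, so $|\widehat\theta-\bar\theta|_*\le C\sqrt m$.

In the variable $u$, the measure $\widetilde\pi$ has potential $\frac12|u|^2+\psi(u)$, whose Hessian is at least $\frac12I$.
Integration by parts gives $\E u=-\E\nabla\psi(u)$, so $|\E\theta-\widehat\theta|_*\le\rho\sqrt m/8$.
By (F1), the covariance of $\widetilde\pi$ is at most $2\widehat\Sigma$.
The matrix $t\widehat J\widehat\Sigma\widehat J^\T$ is at most the identity and has rank at most $Mm$, and $\widehat\Sigma\preceq\Sigma$.
With~\eqref{eq:w1}, this gives $\E|\theta-\E\theta|_*^2\le2(M+3)m$.
For $\rho$ large in terms of $M$ we conclude that $\E|\theta-\bar\theta|_*\le\rho\sqrt m/2$.
Let $\Omega_1=\{|\theta-\bar\theta|_*\le\rho\sqrt m\}$.
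Then (F1) yields $\widetilde\pi(\Omega_1^c)\le e^{-\rho^2m/16}\le e^{-2m}$, provided that $\rho\ge6$.

\emph{Step 4: comparison.}
If $\rho\ge2(\rho_0+\rho_1)$, then Lemma~\ref{lem:conc} and Proposition~\ref{prop:locate} give $\pi_B(\Omega_1^c)\le e^{-2m}$.
On $\Omega_1$, both $\widetilde\pi$ and $\pi_B$ are proportional to $e^{-\Phi}\mu_0$.
Their distance is therefore at most $2e^{-2m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider first the chain in (F2) for the density proportional to $e^{-|u|^2/2-\psi(u)}$.
Its second step samples from the law proportional to $e^{-\psi}Q$, where $Q=\N(\frac v{1+\Delta},\frac\Delta{1+\Delta}I_d)$.
The initial relative entropy is at most $2\sup|\psi|\le\rho^2m$.
By (F2) with $a=1/2$, the relative entropy after $T$ steps is at most $\rho^2me^{-\Delta T/2}\le\rho^2me^{-\ell}$.
By Pinsker's inequality, the total variation distance is then at most $\varepsilon/4$ for large $m$.

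Next we examine the rejection step.
Let $X=\psi(u_2)-\psi(u_1)$, with $u_1,u_2$ independent draws from $Q$.
Then $\E X=0$, and by~\eqref{eq:psi} and (F1),
\[
  \E e^{\lambda X}\le e^{\lambda^2\rho^2m\Delta}=e^{\lambda^2/(4\ell)} .
\]
Weighting the law of $u_1$ by $e^{X-1}$ gives a measure that is exactly proportional to $e^{-\psi}Q$ and has mass at least $e^{-1}$.
Capping the weight at one removes a mass
\[
  \E(e^{X-1}-1)_+\le\E e^{2\ell(X-1)}\le e^{-\ell}.
\]
So each trial is accepted with probability at least $1/4$, and the accepted point has a law within $e^{1-\ell}$ of the correct one.
The error accumulated over $T$ steps is at most $Te^{1-\ell}$.
By Chernoff's bound, $16T$ trials fail to produce $T$ acceptances with probability at most $e^{-T}$.
For large $m$, each of $Te^{1-\ell}$, $e^{-T}$ and $2e^{-2m}$ is at most $\varepsilon/4$.
Together with Proposition~\ref{prop:surrogate}, this proves the error bound on the event of Lemma~\ref{lem:noise}.

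Now that $n_0$, $M$ and $\rho$ are fixed, Stage~1 makes $O(1)$ evaluations, the linearizations make $O(m)$ in total, and the chain makes at most $32T=O(m\log^2(m/\varepsilon))$.
The linear algebra in~\eqref{eq:kalman} and the computation of $\widehat\theta$ and $S$ cost $O(d+Km^2+m^3)$, since $\widehat\Sigma$ is diagonal outside its leading block of size at most $Mm$.
Each trial costs $O(d+Km+m^2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bayes}]
Under the prior, the variables $j^{s+1/2}\theta_j$ are independent standard Gaussians, and $\E\|\theta\|_r^2\le\sum_jj^{-2}$.
By the strong law of large numbers and Markov's inequality, we can choose $R$, independently of $d$, so that $\mu_0(\Theta^c)\le\varepsilon/4$.
Since $\tru\sim\mu_0$,
\[
  \E\|\pi-\pi_B\|_{\TV}=\E\,\pi(B^c)=\mu_0(B^c)\le\varepsilon/4 .
\]
Apply Theorem~\ref{thm:main} with accuracy $\varepsilon/4$, and with $m$ so large that $e^{-m}\le\varepsilon/4$.
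\end{proof}

\subsection{Proof of the Lower Bounds}\label{sub:lower}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $n=\lfloor bm\rfloor$, where $b\le1/2$ is a small constant chosen below.
Let $P$ be the projection onto the block of coordinates $n<j\le2n$, and let $\delta=2^{-s-1/2}Rn^{-s}$.
Every vector $\tru$ supported in the block with $|\tru|=\delta$ belongs to $\Theta$.
For such a vector, put
\[
  \mathcal A=\{\theta:\ |P\theta-\tru|<\delta/2\}.
\]
If $\theta\in\mathcal A$, then the cosine of the angle between $P\theta$ and $\tru$ exceeds $\sqrt3/2$.

In both parts we construct maps with $|\theta-\theta'|\le2|G(\theta)-G(\theta')|$.
They satisfy~\eqref{H4} with $L$ depending only on $R$, because $\|k\|_q\le\|k\|_0^{1-q/r}\|k\|_r^{q/r}$.
We also show that $\E\,\pi_B(\mathcal A^c)\le1/10$.
An algorithm that solves the instance must then output a point of $\mathcal A$ with probability at least $1/2$.
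Let $Q$ be its worst-case number of evaluations.

\emph{(i)}
We use the standard random rotation argument.
Let $G$ act on the block as a Haar distributed orthogonal matrix $U$, and as the identity on the other coordinates.
Let $\tru=\delta U^\T e$, where $e$ is a fixed unit vector in the block.
Then $y=\delta e+\gamma W$ is independent of $U$.
By Lemmas~\ref{lem:noise} and~\ref{lem:conc}, the posterior concentrates on $|h|\le\rho_1\gamma\sqrt m=\rho_1m^{-s}$.
This radius is less than $\delta/2$ if $b$ is small, so $\E\,\pi_B(\mathcal A^c)\le e^{-m}+e^{-2m}$.

Suppose $Q<n$, and count the output as one more query.
By linearity, we may assume that the queries are orthonormal vectors $x_1,\dots,x_{Q+1}$ in the block, whose span contains the block component of the output.
Given the past, $Ux_i$ is uniform on the unit sphere orthogonal to the earlier answers.
So the answers form a uniformly random orthonormal frame, and $\E\sum_i(Ux_i\cdot e)^2=(Q+1)/n$.
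When the output lies in $\mathcal A$, the sum is at least $3/4$.
Hence $Q+1\ge3n/8$.

\emph{(ii)}
Give $\tru$ independent uniformly random entries $\pm\delta/\sqrt n$ on the block, and define
\[
  G(\theta)=\bigl(\theta-\phi(\theta)\tru,\ \delta\phi(\theta)\bigr)\in\R^{d+1},\qquad
  \phi(\theta)=\chi\bigl(16|P\theta-\tru|^2/\delta^2\bigr).
\]
Write $G=(G_1,G_2)$.
Since $\theta=G_1(\theta)+G_2(\theta)\tru/\delta$, we have $|\theta-\theta'|\le2|G(\theta)-G(\theta')|$.
The map $G$ is Lipschitz with an absolute constant.
Its derivative of order $i=2,3$ depends on the directions only through their block components, and has norm at most $C\delta^{1-i}$.
As $|Pk|\le n^{-a}\|k\|_a$ for $a\ge0$, conditions~\eqref{H2} and~\eqref{H3} hold with constants $Cn^{s-2q}$ and $Cn^{2s-2q-r+1}$.
Both exponents are nonpositive for the stated $(q,r,s)$.
So Assumption~\ref{ass} holds with $L$ independent of $n$, $b$ and $\gamma$.

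To locate the posterior we use a testing argument as in~\cite{GGV}.
Fix the signs.
The function $\Lambda_\theta=e^{\Phi(\tru)-\Phi(\theta)}$ is the likelihood ratio of $\theta$ to $\tru$.
Let $H$ be the event $\{y_{d+1}\ge\delta/2\}$, and let $p=e^{-\delta^2/(8\gamma^2)}$.
We have $G_2(\tru)=\delta$ and $G_2=0$ outside $\mathcal A$, so
\[
  \Prob(H^c)\le p,\qquad\E\Bigl[\mathbf 1_H\int_{\mathcal A^c}\Lambda_\theta\dd\mu_0\Bigr]\le p .
\]
On the set $\mathcal A_0$ of Lemma~\ref{lem:ball}, $z=G(\theta)-G(\tru)$ satisfies $|z|^2\le C\gamma^2m$.
Let $\bar z$ be the $\mu_0$-average of $z$ over $\mathcal A_0$.
Jensen's inequality gives
\[
  \int_B\Lambda_\theta\dd\mu_0\ge\mu_0(\mathcal A_0)\,e^{-Cm+W\cdot\bar z/\gamma}.
\]
This is at least $e^{-Cm}$ with probability at least $1-e^{-m}$, where $C$ does not depend on $b$.
Therefore $\E\,\pi_B(\mathcal A^c)\le e^{-m}+p+pe^{Cm}$.
Since $\delta^2/\gamma^2\ge2^{-2s-1}R^2b^{-2s}m$, the right-hand side is at most $1/10$ for small $b$ and large $m$.

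Finally, $G(\tru)=(0,\delta)$, so the data are independent of the signs.
Outside $\mathcal A$, the map $G$ and all its derivatives agree with those of $G_0(\theta)=(\theta,0)$.
Run the algorithm on $G_0$ with the same data and randomness, for at most $Q$ evaluations.
This produces at most $Q+1$ points, including the output, and they are independent of the signs.
By Hoeffding's inequality, each lies in $\mathcal A$ with probability at most $e^{-3n/8}$.
If none does, the run on $G$ is identical and its output misses $\mathcal A$.
Hence $(Q+1)e^{-3n/8}\ge1/2$.
\end{proof}

\section{Auxiliary Results}\label{sec:aux}

\begin{proof}[Proof of Lemma~\ref{lem:noise}]
The bounds for the term $\sqrt{t_n}\,|z|$ in $[z]_n$ follow from the definition of $|\cdot|_n$, from~\eqref{H2} and from~\eqref{eq:stab}.
It remains to treat the noise term.

Let $\mathcal U=\{k:|k|_m\le1\}$ and let $g$ be a standard Gaussian vector.
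Suppose that a linear map $Y$ satisfies $|YP_mk|\le\lambda$ on $\mathcal U$.
The set $YP_m\mathcal U$ spans at most $m$ dimensions.
Applying the Cauchy--Schwarz inequality to the remaining coordinates gives
\[
  \E\sup_{k\in\mathcal U}g\cdot Yk\le\lambda\sqrt m+\Bigl(\sum_{j>m}|Ye_j|^2/w_{m,j}\Bigr)^{1/2}.
\]
We apply this to two maps.
For $Y=J$ we can take $\lambda=C\gamma$, and the sum is at most $L^2\gamma^2\sum_{j>m}(m/j)^{2r}\le C\gamma^2m$.
For $Y=\operatorname{diag}(j^q)$ we can take $\lambda=C\lambda_m$, and the sum is
\[
  m^{2q-2s-1}\sum_{j>m}(m/j)^{2(r-q)}\le C\lambda_m^2m .
\]
Here we used $r-q\ge\eta r>1/2$ and $\eta\le1-q/s$.

Define
\[
  X_1=\sup_{k\in\mathcal U}W\cdot Jk,\qquad X_2=\sup_{\theta\in B,\ k,k'\in\mathcal U}W\cdot D^2G(\theta)[k,k'] .
\]
We have just shown that $\E X_1\le C\gamma\sqrt m$.
By~\eqref{H2},~\eqref{H3} and~\eqref{eq:stab}, the increments of the process defining $X_2$ are dominated by those of
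\[
  C\lambda_m^2\sum_jj^{r-1}g_j\theta_j+C\lambda_m\sum_jj^qg_j'k_j+C\lambda_m\sum_jj^qg_j''k_j',
\]
where $g,g',g''$ are independent standard Gaussian vectors.
The expected supremum over $B$ of the first sum is at most $R(\sum_jj^{-2})^{1/2}$.
So (F3) gives $\E X_2\le C\lambda_m^2\sqrt m$.
As functions of $W$, the variables $X_1$ and $X_2$ have Lipschitz constants at most $\gamma$ and $C\lambda_m^2$.
By (F1), with probability at least $1-2e^{-2m}\ge1-e^{-m}$,
\[
  X_1\le C\gamma\sqrt m,\qquad X_2\le C\lambda_m^2\sqrt m .
\]
On this event,~\eqref{eq:w3} gives, for every $n\le m$,
\begin{align*}
  \gamma t_nn^{-1/2}|W\cdot Jk|&\le C\Bigl(\frac{m\,t_n}{n\,t_m}\Bigr)^{1/2}|k|_n\le C|k|_n,\\
  \gamma t_nn^{-1/2}\bigl|W\cdot D^2G(\theta)[k,k']\bigr|&\le Cn^{-1/2}\sqrt{m\,t_m}\,\lambda_m^2|k|_n|k'|_n=C\tau_mn^{-1/2}|k|_n|k'|_n .
\end{align*}
Since $\tau_m\le\tau_n$, this proves~\eqref{eq:noise}.
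\end{proof}

The next lemma concerns only the prior, and holds for every $\eta$.

\begin{lemma}\label{lem:ball}
There is $C=C(r,s,R)$ such that, for all large $m$ and all $\tru\in\Theta$, the set
\[
  \mathcal A_0=\bigl\{\theta:\ t_m\|h\|_0^2+\|h\|_{(m)}^2\le Cm\bigr\}
\]
is contained in $B$ and satisfies $\mu_0(\mathcal A_0)\ge e^{-Cm}$.
\end{lemma}

\begin{proof}
Let $\nu$ be the product measure with marginals $\N(\tru_j,1/t_m)$ for $j\le m$ and $\N(0,j^{-2s-1})$ for $j>m$.
Then
\[
  \KL(\nu\|\mu_0)\le\frac12\sum_{j\le m}\Bigl(j^{2s+1}(\tru_j)^2+(2s+1)\log\frac mj\Bigr)\le Cm .
\]
By~\eqref{eq:w1} and the first bound in~\eqref{eq:w2}, $\E_\nu(t_m\|h\|_0^2+\|h\|_{(m)}^2)\le Cm$.
So $\nu(\mathcal A_0)\ge1/2$ if the constant defining $\mathcal A_0$ is large.
The inequality $\nu(\mathcal A_0)\log(1/\mu_0(\mathcal A_0))\le\KL(\nu\|\mu_0)+\log2$ now gives the lower bound.
On $\mathcal A_0$,
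\[
  \|h\|_r^2\le m^{2r-2s-1}\bigl(t_m\|h\|_0^2+\|h\|_{(m)}^2\bigr)\le C/m ,
\]
so $\mathcal A_0\subset B$ for large $m$.
\end{proof}

\section{Proof of Proposition~\ref{prop:darcy}}

Here constants may depend on $\Dom,f,C_0,\alpha$ and $R$, but not on $d$ or $K$.
Condition~\eqref{eq:exponents} holds because $s\ge3$.
By Weyl's law $\omega_j\asymp j$, and so by elliptic regularity $\|u\|_{H^i}\asymp\|\theta\|_{i/2-1}$ for each integer $0\le i\le7$.
For $\theta\in B$, the function $u$ is therefore bounded in $H^7\subset C^5(\overline\Dom)$.

\paragraph{Smoothness.}
Write~\eqref{eq:darcy} as $\mathcal L_up=e^{-u}f$, with $\mathcal L_u=-\triangle-\nabla u\cdot\nabla$.
The operator $\mathcal L_u:H^2\cap H_0^1\to L^2$ has a uniformly bounded inverse for $\theta\in B$.
Bootstrapping in $-\triangle p=e^{-u}f+\nabla u\cdot\nabla p$ shows that $p$ is bounded in $H^8$.
Since $H^1\subset L^4$, the map $u\mapsto\mathcal L_u$ is affine and continuous on $H^2$.
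The map $u\mapsto e^{-u}f$ is smooth from $H^2$ to $L^2$, with derivatives bounded on bounded sets.
Differentiating $p=\mathcal L_u^{-1}(e^{-u}f)$, we find that the first three derivatives of $u\mapsto p$, as a map from $H^2$ to $H^2\subset C(\overline\Dom)$, are bounded uniformly for $\theta\in B$.
As $|K^{-1/2}(v(x_i))_i|\le\sup|v|$ for every continuous $v$, conditions~\eqref{H1}--\eqref{H3} hold with $q=0$.

\paragraph{Stability.}
We use the test function of~\cite{BCDPW}.
Let $(u,p)$ and $(u',p')$ correspond to $\theta,\theta'\in B$, and put $\zeta=1-e^{u'-u}$.
Subtracting the two equations gives
\[
  e^u\nabla p\cdot\nabla\zeta-f\zeta=\nabla\cdot\bigl(e^{u'}\nabla(p'-p)\bigr).
\]
Multiply by $-\zeta p$ and integrate by parts on the left, using $p=0$ on $\partial\Dom$:
\[
  \frac12\int_\Dom\zeta^2\bigl(e^u|\nabla p|^2+fp\bigr)=-\int_\Dom\zeta p\,\nabla\cdot\bigl(e^{u'}\nabla(p'-p)\bigr)\le C\|\zeta\|_{L^2}\|p-p'\|_{H^2}.
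\]
By the strong maximum principle and Hopf's lemma, the weight $e^u|\nabla p|^2+fp$ is positive on $\overline\Dom$.
It is bounded below uniformly, because balls of $H^7$ are compact in $C^2$ and $u\mapsto p$ is continuous from $C^2$ to $C^1$.
Since $|\zeta|\asymp|u-u'|$, interpolation between $L^2$ and $H^8$ gives
\[
  \|\theta-\theta'\|_{-1}\le C\|u-u'\|_{L^2}\le C\|p-p'\|_{H^2}\le C\|p-p'\|_{L^2}^{3/4}.
\]
The function $p-p'$ has a bounded Lipschitz constant, and the Voronoi cells of the $x_i$ in $\Dom$ have radius at most $C_0K^{-1/2}$.
Hence $\|p-p'\|_{L^2}\le C(|G(\theta)-G(\theta')|+\gamma)$.
Finally $\|k\|_0\le\|k\|_{-1}^{5/7}\|k\|_{5/2}^{2/7}$, so~\eqref{H4} holds with $\eta=\frac57\cdot\frac34=\frac{15}{28}$.
\qed

\end{document}
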